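\documentclass{article}

\usepackage{times}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ud}{\triangleq}
\newcommand{\sra}{{\rightarrow}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Psim}{P_{\mathrm{sim}}}
\newcommand{\BSim}{\ensuremath{\mathrm{BSim}}}
\newcommand{\Enc}{\ensuremath{\mathrm{Enc}}}
\newcommand{\Quad}{\ensuremath{\mathrm{QUAD}}}
\newcommand{\ar}[1]{\mathsf{#1}}
\DeclareMathOperator{\bit}{bit}
\DeclareMathOperator{\addr}{addr}
\DeclareMathOperator{\nxt}{next}
\DeclareMathOperator{\acc}{acc}

\begin{document}

\title{An Unconditional Near-Quadratic Lower Bound\\ for Simulation on Kripke Structures}
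\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
All known algorithms for the simulation preorder on Kripke structures take essentially quadratic time in the worst case, whereas bisimulation takes quasi-linear time. So far, the evidence that this gap is necessary has rested on unproved hypotheses. We show, with no hypothesis, that every deterministic word RAM algorithm needs $\Omega(n^2/\log^7 n)$ time to decide whether one state simulates another in a structure with $n$ states, even with a single atom and at most two transitions per state. The same bound holds for deciding simulation equivalence and for computing the simulation partition. Thus, as a function of the input size, the classical simulation algorithms are optimal up to logarithmic factors, and simulation is provably harder than bisimulation. The proof shows that simulation is complete for quadratic time under quasi-linear reductions. If one-way functions exist, the exponent $2$ is also optimal for randomized algorithms.
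\end{abstract}

\section{Introduction}
Simulation and bisimulation are the standard relations for comparing a system with its specification and for shrinking a model before verifying it. Simulation equivalence gives the smaller quotient, but it has always been the more expensive to compute. Bisimulation has had a quasi-linear algorithm since 1987~\cite{pt87}, while the worst-case exponent of simulation algorithms has been $2$ since 1995~\cite{bp95,hhk95}. In the conclusion of his paper on a space and time efficient simulation algorithm, Ranzato~\cite{ran14} asked whether lower bounds can be proved for this problem. We answer the question for time, up to logarithmic factors.

\paragraph*{\textbf{State of the Art.}}
Write $\Sigma$ for the states of a Kripke structure, $\sra$ for its transitions and $\Psim$ for its partition into simulation equivalence classes. The $O(|\Sigma||\sra|)$ time bound of \cite{bp95,hhk95} was refined to $O(|\Psim||\sra|)$ by Ranzato and Tapparo~\cite{rt10}. Ranzato~\cite{ran14} came within a factor $\log|\Sigma|$ of that time using only $O(|\Psim|^2\log|\Psim|+|\Sigma|\log|\Sigma|)$ bits, and C\'ec\'e~\cite{cec17} removed this factor. All these time bounds are quadratic already when $|\sra|=O(|\Sigma|)$.

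The matrix of the simulation preorder has $|\Psim|^2$ entries, but this says nothing about the cost of comparing two given states or of computing $\Psim$. Two conditional lower bounds are known. Cairo and Rizzi~\cite{cr17} reduced Boolean matrix multiplication (BMM) to computing the preorder of a dense structure. Groote and Martens~\cite{gm24} derived a quadratic bound for comparing two states from the Strong Exponential Time Hypothesis (SETH). A recent preprint~\cite{oai-eth} announces a refutation of the weaker Exponential Time Hypothesis, which would make that premise false. The following table, where $n=|\Sigma|$, compares these results with ours.

\begin{center}
{\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l||l|l|l|}
\hline
\textbf{Source} & \textbf{Problem} & \textbf{Time lower bound} & \textbf{Assumption}\\
\hline\hline
\cite{cr17} & whole preorder, dense & that of $n\times n$ BMM & hardness of BMM\\
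\cite{gm24} & one pair, sparse & no $O(n^{2-\varepsilon})$ & SETH\\
\hline
Theorem~\ref{main} & one pair, sparse & $\Omega(n^2/\log^7 n)$, deterministic & none\\
Theorem~\ref{random} & one pair, sparse & no $O(n^{2-\varepsilon})$, randomized & one-way functions\\
\hline
\end{tabular}
}
\end{center}

Unconditional polynomial lower bounds for concrete problems go back to Adachi, Iwata and Kasai~\cite{aik84}, who combined a succinct encoding of computations by pebble games with the time hierarchy theorem. We follow the same general method. Bounds of the form $n^{\Omega(k)}$ are also known for existential $k$-pebble games~\cite{ber13}, for intersections of $k$ automata~\cite{sw15} and for $k$-dimensional Weisfeiler--Leman equivalence~\cite{oai-wl}. They are informative for large $k$, while the simulation game has only two tokens. Closest to our result is the recent quadratic bound of Balasubramanian and Majumdar~\cite{bm26} for pushdown reachability on multitape Turing machines. Simulation algorithms rely on random access, so a bound that matches them has to be proved for random access machines (RAMs).

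\paragraph*{\textbf{Contributions.}}
We prove that checking simulation between two structures with $n_1$ and $n_2$ states takes $\Omega(n_1n_2/\log^7(n_1+n_2))$ time on a deterministic word RAM (Theorem~\ref{main}). The structures have one atom and at most two successors per state, so that $O(n_1n_2)$ time suffices. The bound holds at all large sizes with $n_1,n_2\geq\log^8(n_1+n_2)$, and the hard instance for a given algorithm can be built in linear time. It carries over to simulation equivalence, to the computation of $\Psim$ and to every level of the nested simulation hierarchy (Corollary~\ref{variants}). We also show that simulation is complete for quadratic time (Theorem~\ref{complete}), and we treat randomized algorithms under the assumption that one-way functions exist (Theorem~\ref{random}).

All these results come from an encoding of almost $n_1n_2$ steps of an arbitrary RAM program into a single simulation check. The argument has three parts.
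\begin{itemize}
\item[(1)] Consider a monotone system of Boolean equations whose variables are indexed by bit strings and whose dependencies are invariant under exclusive or. We cut each index in two and let each structure store one half. The pairs of states then represent all the variables, and non-simulation is the least solution of the system.
\item[(2)] Systems of this form can execute a RAM with polylogarithmic overhead. Heath, Kolesnikov and Ostrovsky~\cite{hko23} and Heath~\cite{hea23} discovered that circuits with cycles can do so. We adopt their plan of serving single-use memory cells through a permutation network that is programmed on the fly. Their circuits are larger than the computation they perform. We give a self-contained construction with the invariance required in~(1), which lets us compress it to about the square root of its size.
\item[(3)] A simulation algorithm that is too fast can therefore be run, on an instance, inside the computation encoded by that very instance. This is the diagonal argument of the hierarchy theorem for RAMs~\cite{cr73}.
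\end{itemize}

\section{Background}\label{background}

\paragraph*{\textbf{Notation.}}
Let $[N]\ud\{0,\dots,N-1\}$. We identify $[2^k]$ with the strings of $k$ bits. Bit $j$ of $a$ is $\bit_j(a)$, where bit $0$ is the least significant, and $\oplus$ is bitwise exclusive or. Logarithms are binary and $\tilde O$ hides polylogarithmic factors. Circuits are acyclic and use constants, negations and binary conjunctions and disjunctions.

\paragraph*{\textbf{Simulation Preorder and Equivalence.}}
A Kripke structure (KS) $\cK=(\Sigma,\sra,\ell)$ is a finite directed graph in which $\ell$ assigns a set of atoms to each state. A relation $\cS\subseteq\Sigma\times\Sigma$ is a simulation if, for each $(s,t)\in\cS$, we have $\ell(s)=\ell(t)$ and every transition $s\to s'$ is matched by some $t\to t'$ with $(s',t')\in\cS$. The largest simulation is a preorder, written $\leq$. States $s$ and $t$ are simulation equivalent when $s\leq t$ and $t\leq s$, and $\Psim$ is the set of equivalence classes. States of different KSs are compared in the disjoint union.

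We call a KS \emph{binary} if it has a single atom, so that its labels can be written $0$ and $1$, and every state has one or two successors. It is \emph{deterministic} if distinct successors of a state have distinct labels. We study the following restricted problem.
\begin{quote}
$\BSim$: given a deterministic binary KS $\cK_1$ with $n_1$ states, a binary KS $\cK_2$ with $n_2$ states, and states $s_1$ of $\cK_1$ and $s_2$ of $\cK_2$, decide whether $s_1\leq s_2$.
\end{quote}
An instance lists the label and the successors of each state, and has size $n\ud n_1+n_2$. It is \emph{negative} if $s_1\not\leq s_2$. The usual propagation of failed pairs~\cite{bp95,hhk95} solves $\BSim$ in $O(n_1n_2)$ time.

\paragraph*{\textbf{Machine Model.}}
We use the word RAM. A \emph{program} is a finite list of instructions over finitely many registers. When it runs with word size $w$, each register and each of its $2^w$ memory locations holds $w$ bits, initially zero. The instructions, each of unit cost, are: assignment of a constant, addition, subtraction, multiplication, integer division, bitwise operations, shifts, comparisons, conditional jumps, load and store with indirect addressing, reading the next input word (zero after the end), accept and reject. Randomized programs can also draw a random bit.

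An \emph{algorithm} is a program that is run with word size $\kappa\lceil\log m\rceil$ on inputs of $m$ words, for a constant $\kappa$ of its choice. Sequential input is no restriction, since the input can be copied to memory in linear time. By masking results and relocating memory, a program with word size at least $2w$ can run one with word size $w$ as a subroutine, with constant slowdown.

\section{Logical Reduction}\label{logical}

Throughout Sections~\ref{logical} and~\ref{implementation} we fix $k_1,k_2\geq 2$ and let $k\ud k_1+k_2$. An \emph{address} is an element $a\in[2^k]$. We write $a=(u,v)$, where $u\in[2^{k_1}]$ consists of the $k_1$ low bits of $a$ and $v\in[2^{k_2}]$ of the others.

\subsection{Hypercube Systems}
A \emph{hypercube system} is a finite set of \emph{gates}. A gate $g$ has a Boolean variable $g(a)$ for every address $a$, and is defined, for all $a$ at once, by an equation of one of three kinds:
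\begin{align*}
g(a) &\;\Leftrightarrow\; a\in U\times V, && \text{(box)}\\
g(a) &\;\Leftrightarrow\; g_0(a\oplus\mu_0)\vee g_1(a\oplus\mu_1), && \text{(or)}\\
g(a) &\;\Leftrightarrow\; g_0(a\oplus\mu_0)\wedge g_1(a\oplus\mu_1). && \text{(and)}
\end{align*}
The sets $U\subseteq[2^{k_1}]$ and $V\subseteq[2^{k_2}]$, the gates $g_0,g_1$ and the masks $\mu_0,\mu_1\in[2^k]$ depend on $g$ but not on $a$. The sets are given by their characteristic vectors. Cyclic dependencies are allowed. Since the equations are monotone they have a least solution, and we say that $g(a)$ \emph{holds} if it is true in that solution.

A system with $\gamma$ gates has $\gamma2^{k_1}2^{k_2}$ variables. The next result represents it with $O(\gamma(2^{k_1}+2^{k_2}))$ states. It is in the spirit of the two-token games of~\cite{cr17}, and its gadget for conjunction is the familiar one in which the defender forces the attacker's next move (see~\cite{kj06}).

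\begin{theorem}\label{systosim}
From a hypercube system with $\gamma$ gates one can build, in time $O(\gamma(2^{k_1}+2^{k_2}))$, a deterministic binary KS $\cK_1$ and a binary KS $\cK_2$, where $\cK_i$ has $O(\gamma2^{k_i})$ states, with states $L_g(u)$ of $\cK_1$ and $R_g(v)$ of $\cK_2$ such that
\[
g(u,v)\text{ holds}\;\Leftrightarrow\; L_g(u)\not\leq R_g(v).
\]
\end{theorem}
\begin{proof}
Each structure has two states $\top_0$ and $\top_1$, labeled $0$ and $1$, each with transitions to both. Thus $\top_e$ simulates every state labeled $e$. The other states are introduced below, for all $u\in[2^{k_1}]$, $v\in[2^{k_2}]$ and $e\in\{0,1\}$. The states $L^e_g(u)$ and $R^e_g(v)$ have label $e$, and all the remaining ones have label $0$.

If $g$ is a box gate then $L_g(u)\to\top_0$ and $R_g(v)\to\top_0$. In addition, $L_g(u)\to\top_1$ if $u\in U$, and $R_g(v)\to\top_1$ if $v\notin V$. For every other gate $g$, write $\mu_e=(\mu'_e,\mu''_e)$ and add
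\[
L^e_g(u)\to L_{g_e}(u\oplus\mu'_e),\qquad R^e_g(v)\to R_{g_e}(v\oplus\mu''_e).
\]
If $g$ is an or-gate, add $L_g(u)\to L^e_g(u)$ and $R_g(v)\to R^e_g(v)$ for both values of $e$. If $g$ is an and-gate, add instead, for both values of $e$,
\[
L_g(u)\to L^*_g(u)\to L^e_g(u),\qquad
R_g(v)\to R^{*e}_g(v)\to R^e_g(v),\qquad R^{*e}_g(v)\to\top_{1-e}.
\]
The structures have the stated form and size.

\smallskip\noindent
$(\Rightarrow)$ The definition of simulation gives the following facts.
\begin{itemize}
\item[--] For a box gate, $L_g(u)\not\leq R_g(v)$ iff $u\in U$ and $v\in V$.
\item[--] For the other gates, $L^e_g(u)\leq R^e_g(v)$ iff $L_{g_e}(u\oplus\mu'_e)\leq R_{g_e}(v\oplus\mu''_e)$.
\item[--] For an or-gate, $L_g(u)\leq R_g(v)$ iff $L^e_g(u)\leq R^e_g(v)$ for both $e$.
\item[--] For an and-gate, $L^*_g(u)\leq R^{*e}_g(v)$ iff $L^e_g(u)\leq R^e_g(v)$, because the successor labeled $1-e$ is matched by $\top_{1-e}$. Hence $L_g(u)\leq R_g(v)$ iff $L^e_g(u)\leq R^e_g(v)$ for some $e$.
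\end{itemize}
So the truth values of the statements $L_g(u)\not\leq R_g(v)$ form a solution of the system, and this solution contains the least one.

\smallskip\noindent
$(\Leftarrow)$ Let $\cS$ consist of the following pairs:
\begin{itemize}
\item[--] $(s,\top_{\ell(s)})$ for every state $s$ of $\cK_1$;
\item[--] $(L_g(u),R_g(v))$ whenever $g(u,v)$ does not hold;
\item[--] $(L^e_g(u),R^e_g(v))$, and for and-gates also $(L^*_g(u),R^{*e}_g(v))$, whenever $g_e((u,v)\oplus\mu_e)$ does not hold.
\end{itemize}
Pairs of the first and third kind satisfy the simulation condition by construction. Suppose that $g(u,v)$ does not hold. For a box gate, either $L_g(u)$ has no transition to $\top_1$ or $R_g(v)$ has one. For an or-gate, neither argument holds, so both transitions of $L_g(u)$ are matched in $\cS$. For an and-gate, some argument $e$ does not hold, and $L_g(u)\to L^*_g(u)$ is matched by $R_g(v)\to R^{*e}_g(v)$. Thus $\cS$ is a simulation.
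\end{proof}

\subsection{Write-Once Networks}
We shall program hypercube systems in a higher-level notation. A \emph{network} consists of finitely many arrays and rules. An array $\ar X$ has a cell $\ar X[a]$ for each address $a$. A cell is either undefined or contains a bit string, whose length is the \emph{width} of the array. An input $x=(x_0,\dots,x_{m-1})$, with $m\leq2^{k_1}$, is presented in a distinguished array: $\ar{In}[a]=x_a$ for $a<m$ and $\ar{In}[a]=0$ otherwise. A \emph{rule} has the form
\[
\ar X[a]:=f(a,\ar Y_1[a\oplus\mu_1],\dots,\ar Y_r[a\oplus\mu_r])
\quad\text{if}\quad c(a,\ar Y_1[a\oplus\mu_1],\dots,\ar Y_r[a\oplus\mu_r]),
\]
where $\ar X\neq\ar{In}$, $r\geq0$, the $\mu_i$ are fixed masks, and $f$ and $c$ are circuits. The cells $\ar Y_i[a\oplus\mu_i]$ are its \emph{premises} at $a$. The rule \emph{fires} at $a$ if these premises are defined and $c$ is true. The \emph{size} of a network is the sum of the widths of its arrays and of the numbers of inputs, outputs and gates of its circuits.

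A \emph{valuation} is a partial assignment of contents to cells that gives $\ar{In}$ the contents above. It is \emph{closed} if, whenever a rule fires at $a$, the cell $\ar X[a]$ is defined and has the value given by $f$. A network is \emph{consistent} on $x$ if it has a closed valuation. In that case, repeatedly firing rules, starting from $\ar{In}$, never assigns two values to a cell and ends with the least closed valuation. The cells it defines are said to be \emph{derived}.

\begin{lemma}\label{nettosys}
From a network of size $\gamma$ and an input $x$ on which it is consistent one can build, in time $O(\gamma(2^{k_1}+2^{k_2}))$, a hypercube system with $O(\gamma)$ gates, including gates $\ar X_{i,e}$ such that $\ar X_{i,e}(a)$ holds iff $\ar X[a]$ is derived and its bit $i$ is $e$.
\end{lemma}
\begin{proof}
We use the standard double-rail encoding~\cite{gol77}. Constants and the conditions $\bit_j(a)=e$ are boxes. The gate $\ar{In}_{i,1}$ is the box $\{u<m\mid\bit_i(x_u)=1\}\times\{0\}$, and its complement $\ar{In}_{i,0}$ is a union of two boxes. Conjunctions and disjunctions of any arity are expressed by binary ones.

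For a rule $\rho$ as above, let
\[
\mathit{ready}_\rho(a)\;\Leftrightarrow\;\bigwedge_{l=1}^{r}\bigwedge_i
\big((\ar Y_l)_{i,0}(a\oplus\mu_l)\vee(\ar Y_l)_{i,1}(a\oplus\mu_l)\big).
\]
For every wire $z$ of $f$ and $c$ introduce gates $z^0$ and $z^1$. For an input wire, they copy the two gates of the corresponding address bit or premise bit, with the appropriate mask. A negation exchanges the two gates. For $z=y_1\wedge y_2$ we put $z^1\Leftrightarrow y_1^1\wedge y_2^1$ and $z^0\Leftrightarrow y_1^0\vee y_2^0$, and disjunctions are dual. Finally, $\ar X_{i,e}(a)$ is the disjunction, over the rules $\rho$ that assign to $\ar X$, of
\[
\mathit{ready}_\rho(a)\wedge c^1(a)\wedge f_i^e(a), \tag{$*$}
\]
where $f_i$ is the $i$-th output wire of $f$. There are $O(\gamma)$ gates in all.

Give the gates $\ar X_{i,e}$ the truth values claimed in the statement. Every cycle passes through one of them, so this determines all the other gates. If a premise of $\rho$ at $a$ is not derived then $(*)$ is false. Otherwise, by induction on the circuits, $z^e(a)$ is true iff the wire $z$ carries $e$. Hence $(*)$ is true iff $\rho$ fires at $a$ and yields a value whose bit $i$ is $e$. We have therefore obtained a solution, and only variables that are true in it can hold.

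Conversely, consider the firings in the order in which they occur. If the gates that describe the premises of a firing hold, then so do $\mathit{ready}_\rho(a)$ and the gates that describe the values of its wires. By $(*)$, so do the gates that describe the assigned cell.
\end{proof}

\section{Efficient Implementation of Random Access}\label{implementation}

We now execute a RAM program by a network of size $O(k^3)$. A rule looks only at fixed offsets from its own address and cannot overwrite a cell, so both the addressing and the reuse of memory have to be implemented. Let $N\ud2^{k-2}$, and note that inputs have at most $2^{k_1}\leq N$ words.

\subsection{Single-Read Machines}
The following is a sequential form of the single access machines of~\cite{hea23}. A \emph{single-read machine} has an initial state $q_0$, which is a bit string, and three circuits $\addr$, $\nxt$ and $\acc$. It works on a store $Z(0),\dots,Z(3N-1)$. For $a<2N$, the entry $Z(a)$ is $\ar{In}[a]$, padded with zeros. The machine performs exactly $N$ steps, and step $t\in[N]$ computes
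\[
p_t\ud\addr(q_t),\qquad \big(q_{t+1},\,Z(2N+t)\big)\ud\nxt\big(q_t,Z(p_t)\big).
\]
The run is \emph{legal} if $p_t<2N+t$ for all $t$ and the addresses $p_0,\dots,p_{N-1}$ are pairwise distinct. It \emph{accepts} if $\acc(q_N)=1$.

\begin{lemma}\label{singleread}
Fix a deterministic program $\cM$ and a constant $\kappa$. For every $w\leq\kappa k$ there is a single-read machine, with states and entries of $O(k)$ bits and circuits of size $O(k^2)$, whose run on every input $x$ is legal. If $\cM$ with word size $w$ halts on $x$ within $N/(w+1)$ instructions, then the run accepts iff $\cM$ does.
\end{lemma}
\begin{proof}
The memory of $\cM$ is kept as a binary tree of depth $w$, each of whose nodes is an entry with address at least $2N$. An internal node is a pair of pointers and a leaf is a word. The bits of a memory location spell the path to its leaf. The pointer $0$ stands for a subtree whose leaves are all zero.

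The state contains the program counter and the registers of $\cM$, the step number $t$, the number $i$ of input words consumed, a pointer $\pi$ and a depth $e\leq w$. Between instructions, $\pi$ points to the root. Initially $\pi=0$. The entry $N+t$ is always zero, and we call it the \emph{blank} of step $t$.

An instruction other than a load or a store takes one step. An input instruction reads entry $i$ and increments $i$, any other one reads the blank, and the written entry is zero. After $\cM$ halts the machine keeps reading blanks, and $\acc$ tests whether $\cM$ has accepted.

A load or a store at location $\alpha$ takes $w+1$ steps, for $e=0,\dots,w$. Each of them reads entry $\pi$ if $\pi\neq0$ and the blank otherwise.
\begin{itemize}
\item[--] If $e<w$, the entry read is a pair $(\pi_0,\pi_1)$. Let $\beta=\bit_e(\alpha)$. The machine writes this pair with $\pi_\beta$ replaced by $2N+t+1$, which is the address of the next entry to be written, and sets $\pi:=\pi_\beta$.
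\item[--] If $e=w$, the entry read is the content of $\alpha$. A load copies it to a register and writes it again, while a store writes the new content. Then $\pi:=2N+t-w$, which is the address of the new root.
\end{itemize}
Between instructions, the nonzero pointers reachable from $\pi$, including $\pi$, are distinct addresses of entries that have been written and not yet read, and the tree represents the memory of $\cM$. This invariant is preserved because an access reads the nodes of one path, once each, and replaces all of them by fresh entries. Input entries have addresses $i\leq t<N$ and are read at most once, as are blanks. Hence the run is legal. Each instruction takes at most $w+1$ steps, which gives the claim on acceptance.

One step consists of a constant number of arithmetic operations and selections on $O(k)$ bits. The schoolbook circuits for these have size $O(k^2)$.
\end{proof}

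\subsection{Routing}
Fix a legal run. The request of step $t$ has to travel from address $t$ to address $p_t$ through cells used by no other request, and its route cannot depend on later steps. As in~\cite{hea23}, we sort the requests by one bit of their targets at a time.

For $0\leq d\leq k$, the \emph{$d$-group} of $t\in[N]$ is the set of steps $t'\in[N]$ with $\lfloor p_{t'}/2^d\rfloor=\lfloor p_t/2^d\rfloor$. Let $r_d(t)$ be the number of its members that are smaller than $t$, and define
\[
\sigma_d(t)\ud2^d\lfloor p_t/2^d\rfloor+r_d(t).
\]
Since the targets are distinct, $r_d(t)<2^d$. Thus $\sigma_d:[N]\to[2^k]$ is injective, $\sigma_k(t)=t$ and $\sigma_0(t)=p_t$.

For $d\geq1$, the request moves from $\sigma_d(t)$ to $\sigma_{d-1}(t)$ by correcting bits from the least significant upwards. For $0\leq j\leq d$, let $\sigma_{d,j}(t)$ be the address whose bits below position $j$ are those of $\sigma_{d-1}(t)$ and whose other bits are those of $\sigma_d(t)$. Both addresses agree with $p_t$ from position $d$ on, so that
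\[
\sigma_{d,0}(t)=\sigma_d(t),\qquad\sigma_{d,d}(t)=\sigma_{d-1}(t).
\]
Let $\beta_d(t)\ud\bit_{d-1}(p_t)$. The next lemma is the classical packing property of the butterfly~\cite{lei92}.

\begin{lemma}\label{disjoint}
If $t<t'$ and $\beta_d(t)=\beta_d(t')$ then $\sigma_{d,j}(t)\neq\sigma_{d,j}(t')$ for all $0\leq j\leq d$.
\end{lemma}
\begin{proof}
Assume that the two addresses are equal. Their bits from position $d$ on show that $t$ and $t'$ are in the same $d$-group. Since $\beta_d(t)=\beta_d(t')$, they are also in the same $(d-1)$-group. For $i\in\{d-1,d\}$, the difference $\Delta_i\ud\sigma_i(t')-\sigma_i(t)$ then counts the members of their $i$-group in the interval $[t,t')$. Hence $0<\Delta_{d-1}\leq\Delta_d$. Equality of the bits from position $j$ on gives $\Delta_d<2^j$. Equality of the bits below $j$ shows that $2^j$ divides $\Delta_{d-1}$, a contradiction.
\end{proof}

\subsection{The Network}
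The network is given in Figure~\ref{netfig}. The arrays $\ar S$, $\ar T$ and $\ar O$ hold the state before a step, the state after it and the entry written. At level $d$, the array $\ar Q_d$ holds requests, $\ar A_d$ holds answers, and $\ar C_d$ counts the earlier requests of a group according to their bit $d-1$. The store is $\ar A_0$. Requests travel forwards through the arrays $\ar F$, and answers retrace their paths through the arrays $\ar B$.

Every cell mentioned to the right of an assignment is a premise, including the cell of $\ar F$ in rule~(13), whose value is not used. Rule~(4) stands for two rules. A rule with premises at $a-1$ stands for $k$ rules, one for each $i\in[k]$. The $i$-th of these uses the mask $2^{i+1}-1$ and also requires that the lowest nonzero bit of $a$ be bit $i$, in which case $a\oplus(2^{i+1}-1)=a-1$.

\begin{figure}[t]
\centering
\small
\renewcommand{\arraystretch}{1.25}
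\begin{tabular}{|rll|}
\hline
\multicolumn{3}{|l|}{\emph{Processor and store}}\\
(1) & $\ar S[a]:=q_0$ & if $a=0$\\
(2) & $\ar S[a]:=\ar T[a-1]$ & if $a>0$\\
(3) & $\ar Q_k[a]:=\addr(\ar S[a])$ & if $a<N$\\
(4) & $(\ar T[a],\ar O[a]):=\nxt(\ar S[a],\ar A_k[a])$ & \\
(5) & $\ar A_0[a]:=\ar{In}[a]$, padded with zeros & if $a<2N$\\
(6) & $\ar A_0[a]:=\ar O[a\oplus2N]$ & if $a\geq2N$\\
(7) & $\ar{Acc}[a]:=\acc(\ar S[a])$ & \\
\hline
\multicolumn{3}{|l|}{\emph{Counters}}\\
(8) & $\ar C_d[a]:=(0,0)$ & if $2^d\mid a$\\
(9) & $\ar C_d[a]:=\ar C_d[a-1]+(1-b,b)$, where $b=\bit_{d-1}(\ar Q_d[a-1])$ & if $2^d\nmid a$\\
\hline
\multicolumn{3}{|l|}{\emph{Requests}}\\
(10) & $\ar F_{d,\beta,0}[a]:=(p,\;2^{d-1}\lfloor p/2^{d-1}\rfloor+c_\beta)$, & if $\bit_{d-1}(p)=\beta$\\
 & \qquad where $p=\ar Q_d[a]$ and $(c_0,c_1)=\ar C_d[a]$ & \\
(11) & $\ar F_{d,\beta,j+1}[a]:=(p,z)$, where $(p,z)=\ar F_{d,\beta,j}[a\oplus\mu]$ & if $\bit_j(a)=\bit_j(z)$\\
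(12) & $\ar Q_{d-1}[a]:=p$, where $(p,z)=\ar F_{d,\beta,d}[a]$ & \\
\hline
\multicolumn{3}{|l|}{\emph{Answers}}\\
(13) & $\ar B_{d,\beta,d}[a]:=\ar A_{d-1}[a]$, where $(p,z)=\ar F_{d,\beta,d}[a]$ & \\
(14) & $\ar B_{d,\beta,j}[a]:=\ar B_{d,\beta,j+1}[a\oplus\mu]$, where $(p,z)=\ar F_{d,\beta,j}[a]$ & if $\bit_j(a\oplus\mu)=\bit_j(z)$\\
(15) & $\ar A_d[a]:=\ar B_{d,\beta,0}[a]$ & \\
\hline
\end{tabular}
\caption{The network of a single-read machine. The parameters range over $1\leq d\leq k$, $\beta\in\{0,1\}$, $j\in[d]$ and $\mu\in\{0,2^j\}$.}\label{netfig}
\end{figure}

\begin{theorem}[\textbf{Correctness}]\label{netcorrect}
If the run of a single-read machine on $x$ is legal, then its network is consistent on $x$ and derives $\ar{Acc}[N]=\acc(q_N)$.
\end{theorem}
\begin{proof}
\textbf{\emph{Consistency.}}
We exhibit a closed valuation. Let $\ar S[t]=q_t$ and $\ar{Acc}[t]=\acc(q_t)$ for $t\leq N$, and let $\ar A_0[a]=Z(a)$ for $a<3N$. For $t\in[N]$, let $\ar T[t]=q_{t+1}$, $\ar O[t]=Z(2N+t)$ and $\ar Q_0[p_t]=p_t$. For $t\in[N]$, $1\leq d\leq k$, $0\leq j\leq d$ and $\beta=\beta_d(t)$, let
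\begin{align*}
\ar Q_d[\sigma_d(t)]&=p_t, & \ar F_{d,\beta,j}[\sigma_{d,j}(t)]&=(p_t,\sigma_{d-1}(t)),\\
\ar A_d[\sigma_d(t)]&=Z(p_t), & \ar B_{d,\beta,j}[\sigma_{d,j}(t)]&=Z(p_t).
\end{align*}
The two equations on the left then also hold for $d=0$. For $r\in[2^d]$, the cell $\ar C_d[2^dy+r]$ is defined iff at least $r$ steps $t$ satisfy $\lfloor p_t/2^d\rfloor=y$. Its value is $(c_0,c_1)$, where $c_\beta$ counts those among the first $r$ such steps that have $\beta_d(t)=\beta$. All other cells outside $\ar{In}$ are undefined. By the injectivity of $\sigma_d$ and Lemma~\ref{disjoint}, no cell is given two values. We check the rules.
\begin{itemize}
\item[--] Rules (1)--(7) restate the definition of the run. Here we use $\sigma_k(t)=t$, and $a\oplus2N=a-2N$ for $a\geq2N$.
\item[--] Rule (8) is the case $r=0$. If rule (9) fires at $a=2^dy+r$ then $a-1=\sigma_d(t)$, where $t$ is the $r$-th step with $\lfloor p_t/2^d\rfloor=y$. So $\ar C_d[a]$ is defined, and the rule adds the contribution of $t$.
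\item[--] If rule (10) fires then $a=\sigma_d(t)$ and $\beta=\beta_d(t)$ for some $t$. The counter $c_\beta$ is the number of earlier members of the $(d-1)$-group of $t$, namely $r_{d-1}(t)$. The assigned value is therefore $(p_t,\sigma_{d-1}(t))$.
\item[--] If rule (11) fires then $a\oplus\mu=\sigma_{d,j}(t)$ and $z=\sigma_{d-1}(t)$ for some $t$ with $\beta_d(t)=\beta$. The address $a$ agrees with $z$ in bit $j$ and with $\sigma_{d,j}(t)$ elsewhere, so $a=\sigma_{d,j+1}(t)$. Likewise, if rule (14) fires then $a=\sigma_{d,j}(t)$ and $a\oplus\mu=\sigma_{d,j+1}(t)$ for such a $t$, and the assigned value is $Z(p_t)$.
\item[--] If rule (12) or (13) fires then $a=\sigma_{d,d}(t)=\sigma_{d-1}(t)$ for some $t$ with $\beta_d(t)=\beta$, and the assigned values are $p_t$ and $Z(p_t)$, respectively. If rule (15) fires then $a=\sigma_{d,0}(t)=\sigma_d(t)$ for some $t$, and the assigned value is $Z(p_t)$.
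\end{itemize}
Thus the valuation is closed, and every derived cell has the value listed above.

\medskip\noindent
\textbf{\emph{Progress.}}
We show by induction on $t\leq N$ that the following cells are derived: $\ar S[t]$; the cells $\ar A_0[a]$ with $a<2N+t$; and $\ar Q_d[\sigma_d(t')]$ and $\ar C_d[\sigma_d(t')]$ for all $t'<t$ and $d\geq1$. For $t=0$ this follows from rules (1) and (5).

Assume the claim for some $t<N$. Rule (3) derives $\ar Q_k[t]$. Suppose that $\ar Q_d[\sigma_d(t)]$ is derived, with $d\geq1$. If $r_d(t)=0$ then rule (8) derives $\ar C_d[\sigma_d(t)]$. Otherwise $\sigma_d(t)-1=\sigma_d(t')$ for some $t'<t$, and rule (9) derives it. Rules (10)--(12) now derive the cells $\ar F_{d,\beta_d(t),j}[\sigma_{d,j}(t)]$ for $j=0,\dots,d$, and then $\ar Q_{d-1}[\sigma_{d-1}(t)]$. In this way the request crosses all the levels and reaches $p_t$.

By legality $p_t<2N+t$, so $\ar A_0[p_t]$ is derived. For $d=1,\dots,k$ in turn, rules (13)--(15) follow the path backwards and derive $\ar A_d[\sigma_d(t)]$. In particular they derive $\ar A_k[t]$. Finally, rules (4), (2) and (6) derive $\ar S[t+1]$ and $\ar A_0[2N+t]$. This completes the induction, and rule (7) derives $\ar{Acc}[N]$.
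\end{proof}

\subsection{Complexity}
We can now assemble the encoding.

\begin{theorem}[\textbf{Encoding}]\label{encoding}
There is a program $\Enc$ with the following property. For every deterministic program $\cM$ and every constant $\kappa$ there is a constant $c$ such that, given the text of $\cM$, integers $k_1,k_2\geq2$ with $k=k_1+k_2\geq c$, a word size $w\leq\kappa k$ and an input $x$ of at most $2^{k_1}$ words, $\Enc$ builds an instance $I(\cM,w,x,k_1,k_2)$ of $\BSim$ such that:
\begin{itemize}
\item[{\rm (i)}] $\cK_i$ has at most $ck^32^{k_i}$ states, and $\Enc$ takes at most $ck^3(2^{k_1}+2^{k_2})$ time;
\item[{\rm (ii)}] if $\cM$ with word size $w$ halts on $x$ within $2^k/(ck)$ instructions, then it accepts $x$ iff the instance is negative.
\end{itemize}
$\Enc$ works with any word size that is at least $2k$ and suffices to hold the entries of its input.
\end{theorem}
\begin{proof}
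Take the machine of Lemma~\ref{singleread} and its network. Rules (3), (4) and (7) have size $O(k^2)$. After expanding the abbreviations there are $O(k^2)$ other rules, each of which copies, tests or adds $O(k)$ bits and so has size $O(k)$. There are $O(k^2)$ arrays, of width $O(k)$. The network thus has size $O(k^3)$, and it is consistent by Theorem~\ref{netcorrect}.

Apply Lemma~\ref{nettosys} and then Theorem~\ref{systosim}. Let $g=\ar{Acc}_{0,1}$, write the address $N$ as $(u,v)$, and put $s_1=L_g(u)$ and $s_2=R_g(v)$. Then $s_1\not\leq s_2$ iff the single-read machine accepts. This gives (ii) once $c$ is so large that $2^k/(ck)\leq N/(w+1)$.

The network is obtained from the text of $\cM$ by one uniform procedure, in time polynomial in $k$. This time is absorbed by the bound in (i), because $2^{k_1}+2^{k_2}\geq2^{k/2}$. The rest of (i) follows from Lemma~\ref{nettosys} and Theorem~\ref{systosim}. For large $k$, all the masks, state numbers and memory addresses used by $\Enc$ fit in $2k$ bits.
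\end{proof}

\section{Lower Bounds}\label{lower}

\subsection{Deterministic Time}

\begin{theorem}[\textbf{Lower Bound}]\label{main}
For every deterministic algorithm $\cA$ for $\BSim$ there is $\varepsilon>0$ such that the following holds. Whenever $n=n_1+n_2$ is large enough and $n_1,n_2\geq\log^8n$, there is an instance with exactly $n_1$ and $n_2$ states on which $\cA$ takes more than
\[
\varepsilon\,\frac{n_1n_2}{\log^7n}
\]
time. This instance can be built in $O(n)$ time.
\end{theorem}
\begin{proof}
Let $\cD$ be the following program. Its input $x$ consists of the text of a program $\cM$ and of numbers $w,k_1,k_2,n_1,n_2$.
\begin{itemize}
\item[(a)] Build $I(\cM,w,x,k_1,k_2)$ by calling $\Enc$.
\item[(b)] Add isolated states with self-loops until the two structures have $n_1$ and $n_2$ states.
\item[(c)] Run $\cA$ on the result, and accept iff $\cA$ answers that $s_1\leq s_2$.
\end{itemize}
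Let $h\ud\lceil\log n\rceil$. Choose an integer $\kappa'\geq4$, independent of $n$, such that $w\ud\kappa'h$ is at least twice the word size of $\cA$ on instances of size $n$. Let $c\geq1$ be the constant of Theorem~\ref{encoding} for $\cD$ and $\kappa=2\kappa'$. Let $k_i$ be the largest integer with $c(2h)^32^{k_i}\leq n_i$, so that
\[
2^{k_i}>\frac{n_i}{16ch^3}.
\]
Let $x$ consist of the text of $\cD$ and of these five numbers. It has a constant number of words. For large $n$ we have $k_1,k_2\geq2$, $|x|\leq2^{k_1}$ and $c\leq h/2\leq k\leq2h$, whence $2k\leq w\leq\kappa k$. So Theorem~\ref{encoding} applies, and the structures built in (a) have at most $n_1$ and $n_2$ states.

Run $\cD$ on $x$ with word size $w$. Steps (a) and (b) take $O(n)$ time and produce an instance $J$. If $\cA$ takes time $\tau$ on $J$, then $\cD$ halts within $c'(n+\tau)$ instructions, where $c'$ depends only on $\cA$. The time allowed by Theorem~\ref{encoding}(ii) is
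\[
\frac{2^k}{ck}\;\geq\;\frac{n_1n_2}{512\,c^3h^7}.
\]
Moreover, $n\leq2n_1n_2/\min(n_1,n_2)\leq2n_1n_2/\log^8n$. Hence there is $\varepsilon>0$, depending only on $\cA$, such that for large $n$ the inequality $\tau\leq\varepsilon n_1n_2/\log^7n$ would make $\cD$ halt within the allowed time. In that case $\cD$ accepts $x$ iff $J$ is negative, since step (b) does not change the answer. But by step (c) and the correctness of $\cA$, the program $\cD$ accepts $x$ iff $J$ is not negative. Therefore $\tau>\varepsilon n_1n_2/\log^7n$.
\end{proof}

The bound passes to the other usual forms of the problem. Recall the nested simulation preorders~\cite{gv92}: $\leq_0$ relates all states, and $\leq_{j+1}$ is the largest simulation contained in the inverse of $\leq_j$. They form a decreasing sequence of reflexive relations, and $\leq_1$ is $\leq$.

\begin{corollary}\label{variants}
On systems with $n$ states and at most two transitions per state, every deterministic algorithm for one of the following tasks takes $\Omega(n^2/\log^7n)$ time in the worst case:
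\begin{itemize}
\item[{\rm (i)}] for a fixed $j\geq1$, deciding $\leq_j$, or the equivalence it induces, for two states of a binary KS;
\item[{\rm (ii)}] computing $\Psim$ for a binary KS, or just $|\Psim|$ for a KS with two atoms;
\item[{\rm (iii)}] deciding simulation for two states of a labeled transition system with two actions.
\end{itemize}
\end{corollary}
\begin{proof}
We reduce $\BSim$ to each task in linear time, adding $O(1)$ states. The claim then follows from Theorem~\ref{main} with $|n_1-n_2|\leq1$.

(i) Given states $s$ and $t$, add two equally labeled states $s'$ and $t'$ with transitions $s'\to s$, $s'\to t$ and $t'\to t$, as in~\cite{gm24}. This changes no relation between old states. For $j\geq1$ we claim that
\[
\text{(a)}\;\; t'\leq_js'\Leftrightarrow s'\leq_{j-1}t',\qquad\qquad
\text{(b)}\;\; s'\leq_jt'\Leftrightarrow s\leq_jt.
\]
Both forward implications are immediate. For the converse of (a), the identity together with $(t',s')$ is a simulation. For the converse of (b), if $s\leq_jt$ then $\leq_j$ together with $(s',t')$ is a simulation, so it suffices to show $t'\leq_{j-1}s'$. This is trivial for $j=1$. For $j\geq2$ it amounts by (a) to $s'\leq_{j-2}t'$, which is trivial for $j=2$ and follows by induction for $j>2$.

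By (a) and (b), $s\leq_jt$ iff $t'\leq_{j+1}s'$, which reduces each preorder to the next one. Also, $s'\leq_jt'$ implies $t'\leq_js'$ by (a). Hence $s\leq_jt$ iff $s'$ and $t'$ are equivalent for $\leq_j$.

(ii) The partition $\Psim$ decides simulation equivalence. For $|\Psim|$, mark $s'$ and $t'$, and only them, by a second atom, and count the classes with and without the transition $s'\to s$. The two counts agree iff $s\leq t$.

(iii) Label each transition by the label of its target. This preserves simulation between equally labeled states.
\end{proof}

On these systems $|\Psim||\sra|\leq2n^2$. So the algorithms of \cite{bp95,hhk95,rt10,ran14,cec17} are optimal on them up to logarithmic factors, while bisimilarity takes only $O(n\log n)$ time~\cite{pt87}.

\subsection{Completeness and Space}
Let $\Quad$ be the class of languages that a deterministic algorithm decides in $\tilde O(m^2)$ time on inputs of length $m$.

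\begin{theorem}[\textbf{Completeness}]\label{complete}
$\BSim$ is complete for $\Quad$ under many-one reductions that run in $\tilde O(m)$ time. Consequently, for every $\alpha\geq1$, $\BSim$ can be decided simultaneously in polynomial time and $\tilde O(n^\alpha)$ space iff every language in $\Quad$ can be decided simultaneously in polynomial time and $\tilde O(m^\alpha)$ space.
\end{theorem}
\begin{proof}
Membership was noted in Section~\ref{background}. Given a language in $\Quad$, let $\cM$ decide its complement in $O(m^2\log^bm)$ time. Apply Theorem~\ref{encoding} with $k_1=k_2=\lceil\log m+(b+1)\log\log m\rceil$. For large $m$, the program $\cM$ halts within $2^k/(ck)$ instructions, so the input belongs to the language iff $s_1\leq s_2$. The instance is built in $\tilde O(m)$ time, and hence in $\tilde O(m)$ space. The second statement follows by composition.
\end{proof}

A superlogarithmic space lower bound for $\BSim$ would separate logarithmic space from polynomial time, and we do not prove one. Theorem~\ref{complete} shows that a polynomial-time simulation check in $O(n^{2-\varepsilon})$ space would give a polynomial saving in space for every quadratic-time computation.

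\subsection{Randomized Time}
The proof of Theorem~\ref{main} does not apply to a randomized algorithm, whose random bits may not fit in the instance. We replace them by a pseudorandom stream, as is done for fast derandomization in~\cite{ct21}, and use delayed diagonalization~\cite{zak83,mp07}.

One-way functions are meant here to be secure against circuits of polynomial size. We use the following consequence of their existence (\cite{hill99} and \cite[Section~3.3]{gol01}). There are a constant $\theta\geq1$ and a deterministic procedure that expands a seed of $\lambda$ bits into a stream, in $O(\lambda^\theta)$ time per bit, such that for every polynomial $q$ and all large $\lambda$, no circuit of size $q(\lambda)$ distinguishes the first $q(\lambda)$ bits of the stream of a uniform seed from uniform bits with advantage $1/100$.

\begin{theorem}\label{random}
If one-way functions exist then, for every $\varepsilon>0$, no randomized algorithm with error at most $1/3$ decides $\BSim$ in $O(n^{2-\varepsilon})$ time.
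\end{theorem}
\begin{proof}
Let $\cA$ be such an algorithm. We may assume that $\varepsilon<1$ and, by repetition, that its error is at most $1/20$. Fix an integer $r\geq2\theta/\varepsilon$ and let $\lambda_h\ud2^{\lceil h/r\rceil}$, so that $\lambda_h^\theta=O(2^{\varepsilon h/2})$. Let $h_0$ be a large integer and let $H\ud\lambda_{h_0}>h_0$.

We define a program $\cD$ that does not depend on $h_0$ and, as before, receives its own text in its input. For $h_0\leq h\leq H$ and $y\in\{0,1\}^{\lambda_h}$, let $x(h,y)$ consist of this text, of $h_0$ and $h$, and of the bits of $y$. Let
\[
I(h,y)\ud I(\cD,\kappa h,x(h,y),h,h).
\]
Here $\kappa\geq8$ is an integer such that $\kappa h$ is at least twice the word size of $\cA$ on instances of size at most $2^{2h}$. On input $x(h,y)$, with word size $\kappa h$, the program $\cD$ acts as follows.
\begin{itemize}
\item[--] If $h<H$, it makes three trials, taking all random bits from the stream with seed $y$. A trial draws $y'\in\{0,1\}^{\lambda_{h+1}}$, builds $I(h+1,y')$ and runs $\cA$ on it. Then $\cD$ accepts iff at least two trials report a negative instance.
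\item[--] If $h=H$, it builds $I(h_0,y')$ for each of the $2^H$ seeds $y'$ and solves it by the deterministic quadratic algorithm. Then $\cD$ accepts iff fewer than half of these instances are negative.
\end{itemize}
In the first case the instances have size $O(h^32^h)$, so $\cD$ takes $O(h^62^{(2-\varepsilon/2)h})$ time. In the second case it takes $2^{H+O(h_0)}=2^HH^{O(1)}$ time. For large $h_0$, both bounds are below the time $2^{2h}/(2ch)$ allowed by Theorem~\ref{encoding}, and $x(h,y)$ has at most $2^h$ words. Hence, for all $h$ and $y$,
\[
\cD\text{ accepts }x(h,y)\;\Leftrightarrow\;I(h,y)\text{ is negative}. \tag{$\dagger$}
\]

Let $b$ be the verdict of $\cD$ at level $H$, which does not depend on the seed. We show by downward induction on $h$ that $\cD$ gives the verdict $b$ on $x(h,y)$ for at least $9/10$ of the seeds $y$. Assume this for $h+1$, and consider level $h$ with uniform bits in place of the stream. By $(\dagger)$, a trial votes against $b$ with probability at most $1/10+1/20=0.15$. The majority therefore differs from $b$ with probability at most $3\cdot0.15^2<0.07$. As a function of its random bits, this computation is a circuit of size $2^{O(h)}=\lambda_h^{O(1)}$, with constants independent of $h_0$. For large $h_0$, using the stream thus raises the probability to at most $0.08$, which completes the induction.

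Now take $h=h_0$. If $b$ is acceptance then, by $(\dagger)$, at least $9/10$ of the instances $I(h_0,y')$ are negative, so $\cD$ rejects at level $H$. If $b$ is rejection then at most $1/10$ of them are negative, so $\cD$ accepts at level $H$. Both cases contradict the definition of $b$.
\end{proof}

\section{Conclusion and Further Work}
A simulation check between two sparse structures can carry out an arbitrary RAM computation whose length is almost the product of their sizes. As a consequence: (i)~the deterministic time complexity of the simulation preorder, of simulation equivalence and of the simulation partition is quadratic in the input size, up to logarithmic factors; (ii)~each of these problems is harder than its counterpart for bisimulation by an almost linear factor.

Several questions remain. We have not tried to minimize the factor $\log^7n$, and we do not know how to remove the assumption from Theorem~\ref{random}. Our results also leave open whether dense structures with $n$ states admit an $O(n^{3-\varepsilon})$ algorithm~\cite{cr17}. An unconditional lower bound of $n^{2+\varepsilon}$ for them would imply a lower bound of $m^{1+\delta}$, for some $\delta>0$, for the satisfiability of formulas of length $m$. Indeed, $s\leq t$ is expressed by three blocks of quantifiers over $O(n^2)$ bits (a relation, a transition to be matched, and its match), followed by a test in $\tilde O(n^2)$ time. Nondeterministic RAM time reduces to satisfiability with polylogarithmic overhead~\cite{gs89,coo88}, so an $O(m^{1+\delta})$ satisfiability algorithm would eliminate the blocks in turn and decide $s\leq t$ in $\tilde O(n^{2(1+\delta)^3})$ time. Finally, our structures use cycles in an essential way, and $\cK_2$ is nondeterministic. It would be interesting to know whether acyclic or fully deterministic structures also require quadratic time.

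\end{document}
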